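# Beyond the second conformal eigenvalue of spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Petrides–Kim bound for the second eigenvalue to all eigenvalues: every metric conformal to the round metric of $S^n$ satisfies $\lambda_k\mathrm{Vol}^{2/n}<n(2^{k-1}\sigma_n)^{2/n}$ for $k\ge2$, where $\sigma_n$ is the round volume. For each $k$ this is asymptotically sharp as $n\to\infty$. The bound holds even for the harmonic mean of $\lambda_k,\dots,\lambda_{k+n}$. For $k=2$ and $n\geq 3$, both the constant and the number of terms are optimal. We also show that for $n\ge16$, a union of $k$ equal round spheres maximizes $\lambda_k$ only when $k\le2$.

## 1. Introduction

Let $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ be the Laplace eigenvalues of a closed connected Riemannian manifold of dimension $n\ge2$, and put $\bar\lambda_k=\lambda_k\mathrm{Vol}^{2/n}$. Let $g_0$ be the unit round metric on $S^n$, with volume $\sigma_n$. Define $N_{n,k}$ by
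$$\Lambda_k(S^n):=\sup_{g\in[g_0]}\bar\lambda_k(g)=n\,(N_{n,k}\,\sigma_n)^{2/n}.$$
A disjoint union of $k$ equal round spheres corresponds to the value $k$.

### Known results

Hersch [H] and El Soufi–Ilias [EI] proved that $N_{n,1}=1$. Colbois and El Soufi [CE] proved that
$$N_{n,k+1}\ge N_{n,k}+1,\qquad\text{and hence}\qquad N_{n,k}\ge k. \tag{1}$$
In dimension two, $N_{2,2}=2$ by Nadirashvili [N], and $N_{2,k}=k$ for all $k$ by Karpukhin, Nadirashvili, Penskoi and Polterovich [KNPP].

Extending the odd-dimensional result of [GNP], Petrides [P] proved that $\bar\lambda_2<K_n\,n(2\sigma_n)^{2/n}$, where $1<K_n\le1.04$ for $n\ge3$ and $K_n\to1$. Kim [K] removed the factor $K_n$, so that $N_{n,2}=2$. On a general manifold, $\bar\lambda_2\le n(2V_c)^{2/n}$, where $V_c$ is the conformal volume. This is due to Karpukhin–Stern [KS] for surfaces and to Eddaoudi–Girouard [EG] in all dimensions.

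Eddaoudi [E] bounded reciprocal sums on $S^n$ starting at $\lambda_1$ and at $\lambda_2$, with a dimensional loss when $n\ge3$. Wang and Zeng [WZ] recently obtained the sharp bound for $\sum_{i=1}^{n+1}1/\bar\lambda_i$.

For $n\ge3$ and $k\ge3$, the upper bounds I know of are of the form $C(n)k^{2/n}$, due to Korevaar [Kor] and later authors such as Kokarev [Kok]. They have the right growth in $k$, but their constants come from covering arguments and are far from sharp. See [V] for the existence theory of maximizers.

### New results

**Theorem 1.** Let $n\ge2$, $k\ge2$ and $g\in[g_0]$. Then
$$\bar\lambda_k(g)\ \le\ \left(\frac1{n+1}\sum_{i=k}^{k+n}\frac1{\bar\lambda_i(g)}\right)^{-1}<\ n\,(2^{k-1}\sigma_n)^{2/n}. \tag{2}$$
Moreover, on every closed connected $n$-manifold,
$$\bar\lambda_k(M,g)\le n\,\big(2^{k-1}V_c(M,[g])\big)^{2/n}. \tag{3}$$

For $k=2$, inequality (2) strengthens the theorems of Petrides and Kim, and its constant is sharp by (1). The number of terms is also optimal.

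**Theorem 2.** For every $n\ge3$ there is a smooth $g\in[g_0]$ such that the harmonic mean of the $n+2$ numbers $\bar\lambda_2(g),\dots,\bar\lambda_{n+3}(g)$ exceeds $n(2\sigma_n)^{2/n}$.

The results of Kim and of [KNPP] suggest that $2^{k-1}$ might be replaced by $k$, at least for small $k$. This fails already for $k=3$.

**Theorem 3.** If $n\ge16$, then $3<N_{n,3}\le4$. Consequently, for $n\ge16$, we have $N_{n,k}=k$ if and only if $k\le2$.

By (1) and (2),
$$1\le \frac{\Lambda_k(S^n)}{n(k\sigma_n)^{2/n}}\le\Big(\frac{2^{k-1}}k\Big)^{2/n}.$$
Thus (2) is asymptotically sharp, in the sense of [P], for every $k$. Stirling's formula gives $\Lambda_k(S^n)\to2\pi e$ as $n\to\infty$ whenever $1\le k=o(n)$.

Exponential growth in $k$ is unavoidable in a bound for $N_{n,k}$ that is independent of $n$. Indeed, $\lambda_{n+2}(g_0)=2(n+1)$ gives $N_{n,n+2}\ge(2+2/n)^{n/2}\ge2^{(n+1)/2}$. Therefore
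$$2^{(k-1)/2}\le\sup_nN_{n,k}\le2^{k-1}\qquad(k\ge4).$$

We do not determine $N_{n,3}$, and we do not claim that the threshold $16$ is optimal.

Theorem 1 is proved by iterating the folding map of [N, GNP]. A Stiefel–Whitney class computation replaces Petrides' degree lemma, which handles one fold. Theorem 3 is proved by joining three spheres at a single small junction. One of the coordinate functions cannot be matched around a cycle of odd length, and in high dimensions the resulting gain in the eigenvalue outweighs all the losses.

## 2. Iterated folding

Write $S(E)$ for the unit sphere of a Euclidean space $E$. For $|\xi|<1$, consider the Möbius map of $S(E)$ given by
$$\gamma_\xi(x)=\xi+\frac{1-|\xi|^2}{|x+\xi|^2}(x+\xi).$$
We use Hersch's lemma in the form proved in [L, Corollary 5]:

*For every nonzero finite Borel measure $\mu$ on $S(E)$ without atoms, there is a unique $\xi$ with $\int\gamma_\xi\,d\mu=0$. This point depends continuously on $\mu$ in the weak topology.*

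Call a map between round spheres of the same dimension *$J$-piecewise Möbius* if it is Lipschitz and its domain has a partition into $J$ Borel sets, possibly empty, on each of which it agrees with a Möbius map.

**Proposition 4.** Let $\phi:(M,g)\to S^{r-1}$ be an immersion of a closed manifold, and let $f_1,\dots,f_{k-1}\in C(M)$. There is a $2^{k-1}$-piecewise Möbius map $G:S^{r-1}\to S^{r-1}$ such that $u=G\circ\phi$ satisfies
$$\int_Mu\,dv_g=0,\qquad\int_Muf_j\,dv_g=0\quad(1\le j\le k-1).$$

**Proof.** *Step 1: folds.* For $a\in E$ with $0<|a|\le1$, let
$$C_a=\{x\in S(E):\langle x,a/|a|\rangle>1-|a|\}.$$
Let $F_a$ be the conformal reflection across $\partial C_a$ on $C_a$, and the identity elsewhere. Put $F_0=\mathrm{id}$. Each $F_a$ is $2$-piecewise Möbius. If $|a|=1$ and $R_a$ is the linear reflection in $a^\perp$, then
$$F_{-a}=R_aF_a. \tag{4}$$

Suppose that $a_l\to a$, that the maps $u_l:M\to S(E)$ converge to $u$ in $L^1$, and that $u_*dv_g$ has no atoms. Then
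$$F_{a_l}\circ u_l\to F_a\circ u\quad\text{in }L^1. \tag{5}$$
For $a\ne0$ this follows from the joint continuity of $F_a(x)$. For $a=0$, every subsequence has a further subsequence along which $u_l\to u$ a.e. and the caps are empty or shrink to one point $x_0$. Since $u\ne x_0$ a.e., dominated convergence gives (5).

*Step 2: a tower of projective bundles.* A *family of depth $j$* consists of a closed manifold $X$, a Euclidean vector bundle $E\to X$ of rank $r$, and maps
$$u_x=G_x\circ\phi:M\to S(E_x),\qquad x\in X.$$
We require that each $G_x$ be $2^j$-piecewise Möbius, and that $x\mapsto u_x$ be $L^1$-continuous in local trivializations. Each $u_x$ is finite-to-one, so $(u_x)_*dv_g$ has no atoms. The map $\phi$ itself is a family of depth $0$ over a point.

Given a family of depth $j$, let $\pi:X'=\mathbb P(E\oplus\mathbb R)\to X$ be the bundle of lines. Let $L$ be its tautological line bundle, and put $E'=L^\perp$. Then $E'$ has rank $r$, and
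$$E'\oplus L=\pi^*E\oplus\mathbb R. \tag{6}$$
Represent a point of $X'$ over $x$ by a unit vector $z=(a,t)\in E_x\oplus\mathbb R$ with $t\ge0$. The reflection exchanging $(0,1)$ and $-z$ restricts to an isometry
$$T_z:E_x\to z^\perp,\qquad T_zv=\Big(v-\frac{\langle a,v\rangle}{1+t}\,a,\ -\langle a,v\rangle\Big).$$
Set
$$u'_{[z]}=T_z\circ F_a\circ u_x.$$
The representative $z$ is ambiguous only when $t=0$. In that case $T_{-z}=T_zR_a$, so $T_{-z}F_{-a}=T_zF_a$ by (4). Hence $u'$ is well defined. By (5) it is continuous on the closed hemisphere bundle $\{t\geq0\}$, and therefore on its quotient $X'$. So $(X',E',u')$ is a family of depth $j+1$.

*Step 3: characteristic classes.* Write $w_i$ for the Stiefel–Whitney classes. We claim that, in mod $2$ cohomology,
$$w_r(E)^j\ne0\quad\Longrightarrow\quad w_r(E')^{j+1}\ne0. \tag{7}$$
Let $y=w_1(L)$. The Whitney product formula applied to (6) gives
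$$y\,w_r(E')=0,\qquad w_r(E')=\sum_{i=0}^ry^i\,\pi^*w_{r-i}(E).$$
Thus $w_r(E')^2=\pi^*w_r(E)\,w_r(E')$, and so
$$w_r(E')^{j+1}=\sum_{i=0}^ry^i\,\pi^*\big(w_r(E)^jw_{r-i}(E)\big).$$
By the Leray–Hirsch theorem, $1,y,\dots,y^r$ is a basis of $H^*(X';\mathbb Z_2)$ over $H^*(X;\mathbb Z_2)$. The coefficient of $y^r$ above is $w_r(E)^j$. This proves (7).

*Step 4: conclusion.* Start from the family over a point, where $w_r(E)^0=1\neq 0$. After $k-1$ steps we obtain a family of depth $k-1$ with $w_r(E)^{k-1}\ne0$. This class is the top Stiefel–Whitney class of $E^{\oplus(k-1)}$, so every continuous section of that bundle has a zero.

Hersch's lemma, applied in each fibre, gives a continuous family $\hat u_x=\gamma_{\xi(x)}\circ u_x$ with $\int\hat u_x\,dv_g=0$. Choose a zero $x$ of the section
$$x\longmapsto\Big(\int_M\hat u_xf_j\,dv_g\Big)_{j=1}^{k-1},$$
and identify $E_x$ isometrically with $\mathbb R^r$. Then $u=\hat u_x$ has the required properties. ∎

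## 3. Proof of Theorem 1

Let $(f_j)_{j\ge0}$ be an orthonormal basis of eigenfunctions, and let $\phi:M\to S^{r-1}$ be a conformal immersion. Take $u$ from Proposition 4, and put $J=2^{k-1}$ and $V=\mathrm{Vol}(M,g)$.

There are a Borel partition $Z_1,\dots,Z_J$ of $M$ and Möbius maps $\tau_j$ with $u=\tau_j\circ\phi$ on $Z_j$. Lipschitz maps that agree on a set have equal differentials a.e. on that set. Hence $u^*g_0=\rho g$ a.e. for some function $\rho\ge0$, and
$$\int_M\rho^{n/2}dv_g\le J\sup_{\tau\text{ Möbius}}\mathrm{Vol}\big(M,(\tau\circ\phi)^*g_0\big).$$
The components of $u$ are orthogonal to $f_0,\dots,f_{k-1}$. Summing their Rayleigh inequalities, as in [EI, K], gives
$$\lambda_kV\le n\int_M\rho\,dv_g\le nV^{1-2/n}\Big(\int_M\rho^{n/2}dv_g\Big)^{2/n}.$$
By definition, $V_c$ is the infimum over $r$ and $\phi$ of the supremum above. This proves (3).

Now take $M=S^n$ and $\phi=\mathrm{id}$, and scale $g$ so that $V=J\sigma_n$. We shift the spectrum by $\kappa=(n-2)/n$, as Wang and Zeng [WZ] do for $k=1$.

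For a unit vector $s$, put $u_s=\langle u,s\rangle$. Then $|du_s|^2=\rho(1-u_s^2)$ a.e., and
$$\int\rho^{n/2}(1-u_s^2)\,dv_g=\sum_{j=1}^J\int_{\tau_j(Z_j)}\big(1-\langle x,s\rangle^2\big)dv_{g_0}<\frac n{n+1}V.$$
The inequality is strict because $J\ge2$, so some $Z_j$ has a complement of positive measure. Young's inequality $\rho\le\kappa+\frac2n\rho^{n/2}$ now gives
$$\int\big(|du_s|^2+\kappa u_s^2\big)dv_g<\Big(\kappa+\frac2{n+1}\Big)V=\frac{n+\kappa}{n+1}V. \tag{8}$$

Choose orthonormal vectors $s_n,s_{n-1},\dots,s_0$, in this order, so that $s_i$ is orthogonal to the $i$ vectors $\int uf_j\,dv_g$ with $k\le j<k+i$. Each choice imposes at most $n$ linear conditions in $\mathbb R^{n+1}$, so it is possible. Then $u_{s_i}$ is orthogonal to $f_0,\dots,f_{k+i-1}$, and (8) yields
$$\int u_{s_i}^2\,dv_g<\frac{n+\kappa}{n+1}\cdot\frac V{\lambda_{k+i}+\kappa}.$$
Since $\sum_iu_{s_i}^2=1$, we obtain
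$$\frac1{n+1}\sum_{i=k}^{k+n}\frac1{\lambda_i+\kappa}>\frac1{n+\kappa}.$$
The function $x\mapsto x/(1+\kappa x)$ is increasing and concave, and sends $1/\lambda$ to $1/(\lambda+\kappa)$. Jensen's inequality therefore gives $\frac1{n+1}\sum_{i=k}^{k+n}1/\lambda_i>1/n$. This is (2). ∎

## 4. Joining spheres at a small junction

From now on $n\ge3$ and $k\in\{2,3\}$. Write $y=(y_1,y')\in\mathbb R\times\mathbb R^{n-1}$, $y^*=(-y_1,y')$ and $\mathbf e=(1,0)$.

Let $K$ be the union of the closed unit balls centred at $\pm\cos(\pi/k)\mathbf e$. For $k=2$ this is a single ball. Let $\nu$ be the outward unit normal of $K$, and put
$$\Omega=\mathbb R^n\setminus K,\qquad\Gamma=\partial K\cap\{y_1\ge0\}.$$

Let $\mathcal D=\{\Phi\in L^{2n/(n-2)}(\mathbb R^n):\nabla\Phi\in L^2\}$. The space $C_c^\infty$ is dense in $\mathcal D$, which justifies the integrations by parts on unbounded domains below. For $a\in\mathbb R^n$ and $\Phi\in\mathcal D$, define
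$$\mathcal E(a,\Phi)=\int_\Omega|\nabla\Phi|^2-2\int_{\partial K}(a\cdot\nu)\,\Phi.$$
Call $(a_i,\Phi_i)_{i\in\mathbb Z/k}$ *compatible* if, for some constants $c_i$, the functions $U_i=c_i+a_i\cdot y+\Phi_i$ satisfy
$$U_i(y)=U_{i+1}(y^*)\quad\text{for a.e. }y\in\Gamma\text{ and all }i. \tag{9}$$

**Proposition 5.** Let $S(x)=\sum_{l=1}^{n+1}s_lx_l^2$ with $\sum s_l=0$. Let $q$ be a quadratic form on $(\mathbb R^{n+1})^k$ with eigenvalues $\mu_0\le\mu_1\le\cdots$. Suppose that
$$q(A_1,\dots,A_k)\le\sum_i\big(\mathcal E(a_i,\Phi_i)+S(A_i)\big),\qquad A_i=(a_i,b), \tag{10}$$
for all compatible $(a_i,\Phi_i)$ and all $b\in\mathbb R$. Then there are smooth metrics $g_\varepsilon\in[g_0]$ such that, for $0\le j<k(n+1)$ and $\varepsilon\to0$,
$$\bar\lambda_{k+j}(g_\varepsilon)\ge n(k\sigma_n)^{2/n}\Big(1+\frac{(n+1)\mu_j-2|K|}{n\sigma_n}\,\varepsilon^n+o(\varepsilon^n)\Big). \tag{11}$$

**Proof.** *Step 1: the metric.* Use the stereographic parametrization
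$$\Pi(y)=\frac{(y,\ 1-|y|^2/4)}{1+|y|^2/4},\qquad\Pi^*g_0=\frac{|dy|^2}{(1+|y|^2/4)^2}.$$
Put $K_\varepsilon=\Pi(\varepsilon K)$ and $\Omega_\varepsilon=S^n\setminus K_\varepsilon$. Let $\psi=\sum\psi_lx_l^2$ with $\sum\psi_l=0$, to be chosen below. Take $k$ copies of $\overline{\Omega_\varepsilon}$ with the metric $(1+\varepsilon^n\psi)g_0$. For $y\in\Gamma$, identify $\Pi(\varepsilon y)$ in copy $i$ with $\Pi(\varepsilon y^*)$ in copy $i+1$.

The glued space is conformally the round sphere. To see this, apply an inversion centred at a point of $\partial K\cap\{y_1=0\}$. It commutes with $*$ and maps $\Omega\cup\{\infty\}$ onto a wedge of angle $2\pi/k$. For $k=2$ the wedge is a half-space. For $k=3$ the normals of the two balls make an angle $\pi/3$ along the edge, so the wedge has angle $2\pi/3$. On a face of the wedge, $*$ agrees with a rotation by $2\pi/k$ about the edge. Hence $k$ rotated wedges tile $\mathbb R^n\cup\{\infty\}$ with exactly our identifications.

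The metric on each copy is invariant under $*$. The glued metric $g_\varepsilon$ therefore has a continuous positive conformal factor. Approximating this factor uniformly by smooth ones changes the volume and any given eigenvalue arbitrarily little. So it suffices to prove (11) for the glued metric. Since $\int_{S^n}\psi=0$,
$$\mathrm{Vol}(g_\varepsilon)=k\big(\sigma_n-|K|\varepsilon^n+o(\varepsilon^n)\big). \tag{12}$$

For $\ell(x)=A\cdot x$ we have $|d\ell|^2=|A|^2-\ell^2$. The fourth moments of the sphere give
$$P(A):=\int_{S^n}\psi\Big(\frac{n-2}2|d\ell|^2-\frac{n^2}2\ell^2\Big)=-\frac{(n-1)(n+2)\sigma_n}{(n+1)(n+3)}\sum_l\psi_lA_l^2.$$
Every traceless diagonal form arises in this way. We choose $\psi$ so that
$$P(A)+|K|(nb^2-|a|^2)=S(A)\qquad\text{for all }A=(a,b). \tag{13}$$

*Step 2: two uniform estimates.* Functions in $H^1(\Omega_\varepsilon)$ extend to $H^1(S^n)$ with a norm bound independent of $\varepsilon$. Indeed, on the connected Lipschitz domain $B_2\setminus K$ one subtracts the mean, extends, and adds the mean back. This controls the gradient by the gradient, and one then rescales. We use this extension throughout.

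Put $Q(f)=\int_{\Omega_\varepsilon}(|df|^2-nf^2)\,dv_{g_0}$. Suppose that $\varphi$ is orthogonal in $L^2(\Omega_\varepsilon,g_0)$ to the affine functions of $x$. Then, for small $\varepsilon$,
$$Q(\varphi)\ge c\,\|\varphi\|_{H^1(S^n)}^2, \tag{14}$$
with $c>0$ independent of $\varepsilon$. Indeed, by the extension bound and Rellich's theorem, the least Rayleigh quotient of such functions has lower limit at least $\lambda_{n+2}(g_0)=2(n+1)>n$.

*Step 3: reduction.* A function $f\in H^1$ on the glued sphere gives functions $f_i\in H^1(\Omega_\varepsilon)$ with matching traces. Project each $f_i$ in $L^2(\Omega_\varepsilon,g_0)$ onto the affine functions, and require the constant term to vanish. These are $k$ linear conditions. Under them,
$$f_i=\ell_i+\varphi_i,\qquad\ell_i=A_i^\varepsilon\cdot x,\qquad A_i^\varepsilon=(a_i^\varepsilon,b_i^\varepsilon),$$
with $\varphi_i$ as in (14). Require also that $A^\varepsilon=(A_i^\varepsilon)_i$ be orthogonal to the first $j$ eigenvectors of $q$.

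We have defined a subspace of codimension at most $k+j$. By the max–min principle and (12), it suffices to prove
$$\liminf_{\varepsilon\to0}\ \varepsilon^{-n}\int\big(|df|_{g_\varepsilon}^2-nf^2\big)dv_{g_\varepsilon}\ge\mu_j \tag{15}$$
for functions $f=f^\varepsilon$ in this subspace with $\int f^2dv_{g_\varepsilon}=\sigma_n/(n+1)$.

We work along a sequence realizing the lower limit, and may assume that the expression in (15) is bounded above along it. Then the $f_i$ are bounded in $H^1$, and $A^\varepsilon$ is bounded. The integral in (15) equals
$$\sum_iQ(f_i)+\varepsilon^n\sum_i\int_{\Omega_\varepsilon}\psi\Big(\frac{n-2}2|df_i|^2-\frac{n^2}2f_i^2\Big)+O(\varepsilon^{2n}). \tag{16}$$
Since $\ell_i$ is an eigenfunction of the whole sphere with eigenvalue $n$,
$$Q(f_i)=Q(\varphi_i)-2\int_{K_\varepsilon}\big(\langle d\ell_i,d\varphi_i\rangle-n\ell_i\varphi_i\big)-\int_{K_\varepsilon}\big(|d\ell_i|^2-n\ell_i^2\big). \tag{17}$$
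The last two terms are $O(\varepsilon^{n/2}\|\varphi_i\|_{H^1})$ and $O(\varepsilon^n)$. So (14) gives
$$\|\varphi_i\|_{H^1(S^n)}=O(\varepsilon^{n/2}). \tag{18}$$
Along a subsequence, $A_i^\varepsilon\to A_i=(a_i,b_i)$. The normalization of $f$ gives $\sum|A_i|^2=1$, and hence $q(A)\ge\mu_j$.

*Step 4: blow-up.* Put $\Phi_i^\varepsilon(y)=\varepsilon^{-1}\varphi_i(\Pi(\varepsilon y))$. By (18) and the Sobolev inequality, the norms $\|\nabla\Phi_i^\varepsilon\|_{L^2}$ and $\|\Phi_i^\varepsilon\|_{L^{2n/(n-2)}}$ on $B_{1/\varepsilon}$ are bounded. Along a subsequence, $\Phi_i^\varepsilon\rightharpoonup\Phi_i\in\mathcal D$ in $H^1_{\rm loc}(\mathbb R^n)$, and the traces converge in $L^2(\partial K)$.

On $\partial K$ we have
$$\varepsilon^{-1}f_i(\Pi(\varepsilon y))=b_i^\varepsilon/\varepsilon+a_i^\varepsilon\cdot y+\Phi_i^\varepsilon(y)+O(\varepsilon).$$
Since the traces of the $f_i$ match, the numbers $(b_i^\varepsilon-b_1^\varepsilon)/\varepsilon$ are bounded. We may assume that they converge to constants $c_i$. Thus all the $b_i$ equal one number $b$, and $(a_i,\Phi_i)$ is compatible.

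After division by $\varepsilon^n$, the last two terms of (17), with their signs, converge to
$$-2\int_Ka_i\cdot\nabla\Phi_i=-2\int_{\partial K}(a_i\cdot\nu)\Phi_i\qquad\text{and}\qquad|K|(nb^2-|a_i|^2).$$

For the first term, we may assume that $\varepsilon^{-n/2}\varphi_i$ converges weakly in $H^1(S^n)$ and strongly in $L^2$ to a function $\zeta_i$. This function has mean zero. For fixed $R,\delta>0$ and small $\varepsilon$, the sets $\Pi(\varepsilon(B_R\setminus K))$ and $S^n\setminus\Pi(B_\delta)$ are disjoint subsets of $\Omega_\varepsilon$. Apply weak lower semicontinuity on each, and then let $R\to\infty$ and $\delta\to0$. Using $\lambda_1(g_0)=n$, we get
$$\liminf\varepsilon^{-n}Q(\varphi_i)\ge\int_\Omega|\nabla\Phi_i|^2+\int_{S^n}\big(|d\zeta_i|^2-n\zeta_i^2\big)\ge\int_\Omega|\nabla\Phi_i|^2.$$

Finally, the $i$-th integral involving $\psi$ in (16) tends to $P(A_i)$. By (13) and (10), the lower limit in (15) is at least
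$$\sum_i\big(\mathcal E(a_i,\Phi_i)+S(A_i)\big)\ge q(A)\ge\mu_j.\qquad∎$$

## 5. Proof of Theorem 2

Take $k=2$, so that $K$ is the unit ball $B$. The harmonic function $v=(a\cdot y)|y|^{-n}/(n-1)$ satisfies $\partial_\nu v=-a\cdot\nu$ on $\partial B$. Hence
$$\mathcal E(a,\Phi)=\int_\Omega|\nabla(\Phi-v)|^2-\int_\Omega|\nabla v|^2\ge-C|a|^2,\qquad C=\frac{|B|}{n-1}.$$
For $s>C$, condition (10) therefore holds with $S(a,b)=s|a|^2-nsb^2$ and
$$q=(s-C)\Big(|a_1|^2+|a_2|^2+\frac{(b_1-b_2)^2}2\Big)-ns\,\frac{(b_1+b_2)^2}2.$$
Here $\mu_0=-ns$, and $\mu_j=s-C$ for $j\ge1$. Thus $\sum_{j=0}^{n+1}\mu_j=s-(n+1)C$. Fix $s$ so large that
$$\sum_{j=0}^{n+1}\big((n+1)\mu_j-2|B|\big)>0.$$
Taking reciprocals in (11) and summing gives, for small $\varepsilon$,
$$\sum_{i=2}^{n+3}\frac1{\bar\lambda_i(g_\varepsilon)}<\frac{n+2}{n(2\sigma_n)^{2/n}}.\qquad∎$$

## 6. Proof of Theorem 3

Take $k=3$, so that $K$ is the union of the unit balls centred at $\pm\mathbf e/2$. Let $|B|$ be the volume of the unit ball of $\mathbb R^n$, and put
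$$m=n-1,\qquad W=W_n=\int_0^\pi\sin^n\theta\,d\theta,\qquad p=p_n=\frac1W\int_0^{\pi/3}\sin^n\theta\,d\theta.$$

Let $(a_i,\Phi_i)$ be compatible, with $a_i=(\alpha_i,a_i')$. Split $\Phi_i$ into its even and odd parts under $y'\mapsto-y'$. By symmetry,
$$\mathcal E(a_i,\Phi_i)=\mathcal E(\alpha_i\mathbf e,\Phi_i^{\rm even})+\mathcal E((0,a_i'),\Phi_i^{\rm odd}), \tag{19}$$
and $(\alpha_i\mathbf e,\Phi_i^{\rm even})$ is again compatible. We estimate the two terms separately.

### The transverse directions

**Lemma 6.** For all $a'\in\mathbb R^{n-1}$ and $\Phi\in\mathcal D$,
$$\mathcal E((0,a'),\Phi)\ge-\beta_\perp|a'|^2,\qquad\beta_\perp=\frac{2|B|}m\Big(1+\frac{3n}{n^2-4}\Big).$$

**Proof.** Let $r=\min_\pm|y\pm\mathbf e/2|$, and consider the Lipschitz vector field $Z=\min(1,r^{-n})\,(0,y')$. For $a=(0,a')$, put
$$Y_a=\frac{(\operatorname{div}Z)\,a-\partial_aZ}{n-2}.$$
This field belongs to $L^2$, is divergence-free on $\mathbb R^n$ in the sense of distributions, and equals $a$ in $K$. So $\int_Ka\cdot\nabla\Phi=-\int_\Omega Y_a\cdot\nabla\Phi$, and
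$$\mathcal E(a,\Phi)=\int_\Omega\big(|\nabla\Phi|^2+2Y_a\cdot\nabla\Phi\big)\ge-\int_\Omega|Y_a|^2.$$

In $\Omega$, the first component of $Y_a$ vanishes and the remaining components are
$$\frac{r^{-n}}{n-2}\Big[\Big(n-2-\frac{n|y'|^2}{r^2}\Big)a'+\frac{n\,(a'\cdot y')}{r^2}\,y'\Big].$$
Let $\tau^2=1-|y'|^2/r^2$. Summing $|Y_a|^2$ as $a'$ runs over an orthonormal basis gives
$$r^{-2n}\Big(1+\frac{(n\tau^2-2)^2}{n-2}\Big).$$
Bound the integral over each half of $\Omega$ by the integral over the whole exterior of the corresponding ball. The spherical means of $\tau^2$ and $\tau^4$ are $1/n$ and $3/(n(n+2))$, so the mean of $(n\tau^2-2)^2$ is $3n/(n+2)$. Also $\int_{|y|>1}|y|^{-2n}dy=|B|$. The integral of the sum is therefore at most $m\beta_\perp$. By $O(n-1)$-symmetry, $\int_\Omega|Y_a|^2\le\beta_\perp|a'|^2$. ∎

### The longitudinal direction

**Lemma 7.** If $(\alpha_i\mathbf e,\Phi_i)_{i\in\mathbb Z/3}$ is compatible, then
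$$\sum_i\mathcal E(\alpha_i\mathbf e,\Phi_i)\ge\beta_1\sum_i\alpha_i^2,\qquad\beta_1=\frac{2|B|}m\left(\frac{n^2}4\cdot\frac{(1-3p)^2}{1+\frac34(n-6)p}-1\right).$$

**Proof.** Let $\Omega_+=\Omega\cap\{y_1>0\}$. Write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the Dirichlet inner product and seminorm on $\Omega_+$. On $\Gamma$ put $t=y_1-\frac12=\nu_1$, so that $t\in[-\frac12,1]$. Define the harmonic functions
$$v=\frac{y_1-\frac12}{|y-\mathbf e/2|^n},\qquad h=v-\frac{y_1+\frac12}{|y+\mathbf e/2|^n}.$$
On $\Gamma$ we have $v=t$ and $\partial_\nu v=-mt$. Comparison with the whole exterior of one ball gives $\|v\|^2\le m|B|$.

*Step 1: completing the square.* On $\Omega_+$ put $\Phi_i^+(y)=\Phi_i(y)$ and $\Phi_i^-(y)=\Phi_i(y^*)$. Their difference vanishes on $\{y_1=0\}$, so Green's formula gives
$$\int_{\partial K}\nu_1\Phi_i=\int_\Gamma t\,(\Phi_i^+-\Phi_i^-)=\frac1m\langle v,\Phi_i^+-\Phi_i^-\rangle.$$
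Therefore
$$\mathcal E(\alpha_i\mathbf e,\Phi_i)=\Big\|\Phi_i^+-\frac{\alpha_i}mv\Big\|^2+\Big\|\Phi_i^-+\frac{\alpha_i}mv\Big\|^2-\frac{2\alpha_i^2}{m^2}\|v\|^2.$$
Pair the first square for $i$ with the second square for $i+1$, and use $\|X\|^2+\|Y\|^2\ge\frac12\|X-Y\|^2$. This gives
$$\sum_i\mathcal E(\alpha_i\mathbf e,\Phi_i)\ge\frac12\sum_i\|\Theta_i\|^2-\frac{2|B|}m\sum_i\alpha_i^2, \tag{20}$$
where $\Theta_i=\Phi_i^+-\Phi_{i+1}^--(\alpha_i+\alpha_{i+1})v/m$. By (9),
$$\Theta_i=\text{const}-\frac nm(\alpha_i+\alpha_{i+1})\,t\quad\text{on }\Gamma. \tag{21}$$

*Step 2: testing against $h$.* The function $h$ is even in $y_1$, so its normal derivative vanishes on $\{y_1=0\}$. Put $z=(2+2t)^{-n/2}$. On $\Gamma$ we have $|y+\mathbf e/2|^2=2+2t$, and hence
$$h=t-(1+t)z,\qquad\frac{dh}{dt}=1+\frac{n-2}2z,\qquad-\partial_\nu h=mt+\Big(t-\frac n2(1+t)\Big)z.$$
The function $\Psi(t)=(1-t^2)^{m/2}(1-z)$ vanishes at $t=-\frac12$ and at $t=1$. Direct differentiation shows that
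$$\Psi'=(1-t^2)^{(n-3)/2}\,\partial_\nu h.$$
For functions of $t$, the surface measure of $\Gamma$ is $\frac{m|B|}W(1-t^2)^{(n-3)/2}dt$. So if $\Theta\in\mathcal D|_{\Omega_+}$ equals a $C^1$ function $\zeta(t)$ on $\Gamma$, then
$$\langle h,\Theta\rangle=-\int_\Gamma\zeta\,\partial_\nu h=\frac{m|B|}W\int_{-1/2}^1\Psi\,\zeta'\,dt. \tag{22}$$

Put $I_j=W^{-1}\int_{-1/2}^1(1-t^2)^{m/2}z^j\,dt$. The substitution $t=\cos2\theta$ gives
$$I_0=1-p,\qquad I_1=2p,\qquad I_2=\frac2W\int_0^{\pi/3}\Big(\frac{\tan\theta}2\Big)^nd\theta=\frac1W\int_0^{\sqrt3/2}\frac{4x^n}{1+4x^2}\,dx.$$
On the other hand,
$$p=\frac1W\int_0^{\sqrt3/2}\frac{x^n\,dx}{\sqrt{1-x^2}}\le\frac2W\int_0^{\sqrt3/2}x^n\,dx. \tag{23}$$
Since $1+4x^2\le4$ on this interval, $I_2\ge p/2$.

Applying (22) to $h$, and to $\Theta_i$ with (21), we find
$$\|h\|^2=m|B|\Big(I_0-I_1+\frac{n-2}2(I_1-I_2)\Big)\le m|B|\Big(1+\frac34(n-6)p\Big),$$
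$$\langle h,\Theta_i\rangle=-n|B|(1-3p)(\alpha_i+\alpha_{i+1}).$$
By the Cauchy–Schwarz inequality,
$$\|\Theta_i\|^2\ge\frac{n^2|B|}m\cdot\frac{(1-3p)^2}{1+\frac34(n-6)p}\,(\alpha_i+\alpha_{i+1})^2.$$

*Step 3: the odd cycle.* We have
$$\sum_{i\in\mathbb Z/3}(\alpha_i+\alpha_{i+1})^2=\sum_i\alpha_i^2+\Big(\sum_i\alpha_i\Big)^2\ge\sum_i\alpha_i^2.$$
Substituting the last two estimates into (20) proves the lemma. ∎

### Conclusion

Put $T=\beta_1-m\beta_\perp$. For $A=(\alpha,a',b)\in\mathbb R\times\mathbb R^{n-1}\times\mathbb R$, the diagonal form
$$S(A)=\frac T{n+1}|A|^2-\beta_1\alpha^2+\beta_\perp|a'|^2$$
is traceless. By (19) and Lemmas 6 and 7, condition (10) holds with $q=\frac T{n+1}\sum_i|A_i|^2$. Proposition 5 gives
$$\bar\lambda_3(g_\varepsilon)\ge n(3\sigma_n)^{2/n}\Big(1+\frac{T-2|K|}{n\sigma_n}\,\varepsilon^n+o(\varepsilon^n)\Big).$$
Since $|K|<2|B|$, it remains to show that $T>4|B|$. This is the inequality
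$$\frac{n^2}{4(n-1)}\cdot\frac{(1-3p_n)^2}{1+\frac34(n-6)p_n}>3+\frac1{n-1}+\frac{3n}{n^2-4}. \tag{24}$$

We have $W_{16}=12870\,\pi/2^{16}$, so (23) gives
$$p_{16}\le\frac{6561\sqrt3}{17\cdot12870\,\pi}<\frac1{60}.$$
Next, $\sin\theta\le\sqrt3/2$ on $[0,\pi/3]$, and $W_{n+1}\ge W_{n+2}=\frac{n+1}{n+2}W_n$. Hence, for $n\ge16$,
$$(n+1)\,p_{n+1}\le\frac{\sqrt3}2(n+2)\,p_n\le n\,p_n.$$
It follows that $p_n\le\frac4{15n}$ for all $n\ge16$. Consequently
$$1-3p_n\ge\frac{19}{20},\qquad1+\frac34(n-6)p_n\le\frac{6(n-1)}{5n}.$$
The left side of (24) is therefore at least
$$\Big(\frac{19}{20}\Big)^2\frac{5n^3}{24(n-1)^2}.$$
This expression increases for $n\ge16$ and exceeds $3.4$ at $n=16$. The right side of (24) decreases with $n$, and at $n=16$ it equals $3+\frac9{35}<3.3$. So (24) holds for all $n\ge16$.

Thus $N_{n,3}>3$ for $n\ge16$, and Theorem 1 gives $N_{n,3}\le4$. By (1), $N_{n,k}>k$ for all $k\ge3$, whereas $N_{n,1}=1$ and $N_{n,2}=2$. ∎

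## References

[CE] B. Colbois, A. El Soufi, *Extremal eigenvalues of the Laplacian in a conformal class of metrics: the "conformal spectrum"*, Ann. Global Anal. Geom. 24 (2003).

[E] M. Eddaoudi, *Lower bounds for the sum of the reciprocals of eigenvalues of bounded domains in $\mathbb R^n$, spheres, and closed orientable surfaces*, arXiv:2502.13089.

[EG] M. Eddaoudi, A. Girouard, *Upper bounds for the second nonzero eigenvalue of the Laplacian via folding and conformal volume*, arXiv:2501.08761.

[EI] A. El Soufi, S. Ilias, *Immersions minimales, première valeur propre du laplacien et volume conforme*, Math. Ann. 275 (1986).

[GNP] A. Girouard, N. Nadirashvili, I. Polterovich, *Maximization of the second positive Neumann eigenvalue for planar domains*, J. Differential Geom. 83 (2009).

[H] J. Hersch, *Quatre propriétés isopérimétriques de membranes sphériques homogènes*, C. R. Acad. Sci. Paris 270 (1970).

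[K] H. N. Kim, *Maximization of the second Laplacian eigenvalue on the sphere*, Proc. Amer. Math. Soc. 150 (2022); arXiv:2011.11494.

[KNPP] M. Karpukhin, N. Nadirashvili, A. Penskoi, I. Polterovich, *An isoperimetric inequality for Laplace eigenvalues on the sphere*, J. Differential Geom. 118 (2021).

[Kok] G. Kokarev, *Conformal volume and eigenvalue problems*, arXiv:1712.08150.

[Kor] N. Korevaar, *Upper bounds for eigenvalues of conformal metrics*, J. Differential Geom. 37 (1993).

[KS] M. Karpukhin, D. Stern, *Min-max harmonic maps and a new characterization of conformal eigenvalues*, J. Eur. Math. Soc. 26 (2024).

[L] R. S. Laugesen, *Well-posedness of Hersch–Szegő's center of mass by hyperbolic energy minimization*, Ann. Math. Québec 45 (2021).

[N] N. Nadirashvili, *Isoperimetric inequality for the second eigenvalue of a sphere*, J. Differential Geom. 61 (2002).

[P] R. Petrides, *Maximization of the second conformal eigenvalue of spheres*, Proc. Amer. Math. Soc. 142 (2014); arXiv:1206.0229.

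[V] D. Vinokurov, *Eigenvalue optimization in higher dimensions and $p$-harmonic maps*, arXiv:2601.17896.

[WZ] Z. Wang, Q. Zeng, *Improvements of classical eigenvalue inequalities II: sharp reciprocal sums of minimal immersions*, arXiv:2612.05232.
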